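\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\step}[1]{\medskip\noindent\underline{\it #1}}

\begin{document}
\title[Fife-McLeod's Theorem in Multidimensional Periodic Media]
{Fife-McLeod's Theorem for the Porous Medium Equation in Multidimensional Periodic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

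\begin{abstract}
We determine the large time behavior of compactly supported solutions of $u_t=\Delta u^m+f(x,u)$ in $\R^N$, $N\geq 2$, when $f$ is periodic in $x$, monostable, and strictly concave as a function of $u^m$. This covers the porous Fisher equation with arbitrary smooth positive periodic coefficients. First we show that the arrival times of time-monotone solutions satisfy a mean value inequality on $\Z^N$. Next we deduce that the Wulff shape of the {\it periodic traveling sharp waves} is uniformly convex and of class $C^{2,\alpha}$. Finally we prove that every solution converges to these waves, uniformly in $\R^N$, with a {\it logarithmic delay} and a {\it convergent shift} in every direction. No regularity of the free boundary is used.
\end{abstract}

\maketitle

\section{Introduction}
Consider the porous medium equation with a spatially periodic reaction:
\begin{equation}\label{E}
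u_t=\Delta u^m+f(x,u),\qquad x\in\R^N,\ t>0, \tag{E}
\end{equation}
where $m>1$, $N\geq 2$, and the initial datum is bounded, nonnegative and compactly supported. This is a standard model for a population which disperses in order to avoid crowding \cite{GN,GM}. The occupied region is bounded at each time. We ask where its boundary lies for large $t$, and what the solution looks like near it.

The prototype of an answer is the theorem of Fife and McLeod \cite{FM}: a spreading solution of the bistable equation $u_t=u_{xx}+f(u)$ converges uniformly to a pair of traveling waves with constant shifts. For degenerate diffusion the relevant waves are {\it sharp}, that is, they vanish ahead of a free boundary. The homogeneous one dimensional case is treated in \cite{Biro,DQZ,Garriz}, and two further cases are known. Du, Quir\'os and Zhou \cite{DQZ} proved that, for $f=u(1-u)$ and radial data in $\R^N$,
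\begin{equation}\label{DQZ}
\sup_{x}\big|u(x,t)-U\big(|x|-c_*t+(N-1)c_\sharp\log t-r_0\big)\big|\to0\quad\mbox{as }t\to\infty,
\end{equation}
where $U$ is the sharp wave and $c_*$ its speed. For non-radial data they located the free boundary up to a bounded error. Lou and Lu \cite{LL} (see also \cite{Lou}) considered periodic reactions in dimension one. They constructed a periodic traveling sharp wave by the renormalization method of \cite{DGM}, and proved that spreading solutions converge to it. Both works depend on having a single space variable, the first through the ordinary differential equation for the profile and the second through intersection numbers.

Periodic media in dimension $N\geq2$ are much less understood, even for linear diffusion. The Freidlin-G\"artner formula \cite{FG,Wein,Rossi} locates the front up to $o(t)$: it is close to the boundary of $t\mathcal W$, where $\mathcal W$ is the Wulff shape of the wave speeds. For Fisher-KPP reactions Shabani \cite{Sha} reduced the error to $O(1)$ by means of the linearization at $u=0$. Sharp waves are not governed by this linearization, and in this respect they resemble bistable and combustion waves. For the latter, Guo, Hamel and Rossi \cite{GHR} showed that wave profiles appear along {\it some} sequences of points, and raised the question of full convergence. They also point out that $\mathcal W$ may have corners, although the speeds can be smooth functions of the direction \cite{Guo}. For \eqref{E} there is one more obstacle: the free boundary cannot be expected to be smooth, since holes may form and close in every period of the medium.

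In this paper we prove the analogue of \eqref{DQZ} for \eqref{E}, with no symmetry of the data and no smallness of the heterogeneity. The work has three parts.

(1) We attach to each time-monotone solution a function on $\Z^N$, its {\it phase}, and a Markov chain on $\Z^N$. The difference of two phases is subharmonic for the chain, and harmonic up to an almost quadratic error (Proposition \ref{prop:mv}).

(2) We use this to construct the sharp waves, and to show that $\mathcal W$ has neither corners nor flat points (Theorem \ref{thm:waves}).

(3) We expand the phase of a spreading solution up to $o(1)$, and deduce the convergence to the sharp waves (Theorem \ref{thm:main}).

\medskip
We assume throughout that
\begin{equation}\label{F}
\left\{\begin{array}{l}
f \mbox{ is $\Z^N$-periodic in $x$ and of class $C^\infty$ for } u>0,\\
f,\ f_u,\ uf_{uu}\mbox{ are locally H\"older continuous in }\R^N\times[0,\infty),\\
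f(x,0)=0,\ \mbox{ and there is $M>0$ such that $f(x,u)<0$ for }u\geq M,
\end{array}\right.\tag{F}
\end{equation}
and that, for some constants $\Lambda_\pm$,
\begin{equation}\label{C}
0<\Lambda_-\leq \Lambda(x,u):=f_u(x,u)-\frac{uf_{uu}(x,u)}{m-1}\leq\Lambda_+\quad\mbox{ in }\R^N\times[0,M].\tag{C}
\end{equation}
Since $\partial_w^2[f(x,w^{1/m})]=-(m-1)m^{-2}u^{1-2m}\Lambda$ at $w=u^m$, condition \eqref{C} says that $f$ is strictly concave in $u^m$. It also gives $r(x):=f_u(x,0)=\Lambda(x,0)>0$. The basic examples are
$$
f(x,u)=r(x)u-r_1(x)u^{m'},\qquad m'\geq m,
$$
with arbitrary smooth positive periodic $r$ and $r_1$; here $\Lambda=r+\frac{m'(m'-m)}{m-1}r_1u^{m'-1}$. They include the logistic reaction for $1<m\leq2$, and the pressure-limited growth law $u(r-r_1u^{m-1})$ for every $m>1$.

Under these assumptions \eqref{E} has a unique positive periodic steady state $\bar u$ (Lemma \ref{lem:steady}). A {\it periodic traveling sharp wave} with slope $p\in\R^N\setminus\{0\}$ is an entire solution $U\not\equiv0$, with $0\leq U\leq\bar u$, such that
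$$
U(x+j,t+p\cdot j)=U(x,t)\ \mbox{ for }j\in\Z^N,\qquad U(x,t)=0\ \mbox{ for } t-p\cdot x\ll-1 .
$$
Its direction is $\hat p:=p/|p|$ and its speed is $1/|p|$.

\begin{thm}[{\bf Sharp waves and the Wulff shape}]\label{thm:waves}
Assume \eqref{F} and \eqref{C}.
\begin{enumerate}[{\rm (i)}]
\item In each direction $e\in S^{N-1}$ there is exactly one periodic traveling sharp wave, up to shifts in time. Denote its speed by $c(e)$. The waves $U_p$, $p\in\Sigma:=\{e/c(e)\}$, increase in $t$, tend to $\bar u$ as $t-p\cdot x\to\infty$, and can be normalized so as to depend continuously on $p$.
\item For some $\alpha\in(0,1)$, $\Sigma$ is a closed convex hypersurface of class $C^{2,\alpha}$ with positive principal curvatures. Consequently
$$
\gamma(x):=\max_{e\in S^{N-1}}\frac{x\cdot e}{c(e)}
$$
is $C^{2,\alpha}$ in $\R^N\setminus\{0\}$, $\nabla\gamma$ maps $S^{N-1}$ bijectively onto $\Sigma$, and the Wulff shape $\mathcal W=\{\gamma\leq1\}$ is uniformly convex and of class $C^{2,\alpha}$.
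\end{enumerate}
\end{thm}

Our main result is the following.

\begin{thm}[{\bf Fife-McLeod's theorem in periodic media of any dimension}]\label{thm:main}
Assume \eqref{F} and \eqref{C}. There is a H\"older continuous function $\kappa$ on $S^{N-1}$, depending only on the equation and satisfying
\begin{equation}\label{kappa-bounds}
\frac{N-1}{2\Lambda_+}\leq\kappa\leq\frac{N-1}{2\Lambda_-},
\end{equation}
with the following property. Let $u$ be the solution of \eqref{E} with a bounded, nonnegative, compactly supported datum $u_0\not\equiv0$. Then there is $t^*\in C(S^{N-1})$ such that, with
$$
u^*(x,t):=U_{\nabla\gamma(x)}\big(x,\ t-\kappa(\hat x)\log t-t^*(\hat x)\big),\qquad x\neq0,
$$
the following hold.
\begin{enumerate}[{\rm (i)}]
\item $\sup_{x\neq0}|u(x,t)-u^*(x,t)|\to0$ as $t\to\infty$.
\item The Hausdorff distance between $\{u(\cdot,t)>0\}$ and $\{u^*(\cdot,t)>0\}$ tends to $0$.
\item For some $C$ and all large $t$, the free boundary of $u(\cdot,t)$ lies in
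$$
\big\{x : |\gamma(x)-t+\kappa(\hat x)\log t|\leq C\big\}.
$$
\end{enumerate}
\end{thm}

\begin{remark}\rm
The coefficient $\kappa$ is given by formula \eqref{kappa-def}. If $f=ru-r_1(x)u^m$ with constant $r$, then \eqref{kappa-bounds} gives $\kappa\equiv(N-1)/(2r)$, whatever $r_1$ is. For $m=2$ and $f=u(1-u)$, where $c_*=1$, this is \eqref{DQZ} with $c_\sharp=1/2$. Direction-dependent shifts such as $t^*$ are known for homogeneous semilinear equations \cite{Rou,RRR}.
\end{remark}

\begin{remark}\rm
Condition \eqref{C} is essential to our method. We do not treat the bistable and combustion reactions of \cite{LL}, nor $u(1-u)$ for $m\geq3$. We obtain an algebraic rate for the phase of monotone solutions (Proposition \ref{prop:phase}), but we claim no rate in Theorem \ref{thm:main}.
\end{remark}

\begin{remark}\rm
The new ingredients are an exact identity for the arrival times of two solutions (Lemma \ref{lem:id}), and the fact that under \eqref{C} the adjoint linearized equation preserves monotonicity in time (Lemma \ref{lem:step}). Several other tools are borrowed. Lemma \ref{lem:scaling} is the homogeneity argument of \cite{BC,Biro}. The Markov chain is obtained by the splitting technique of \cite{AN,Num}. Step 1 of Lemma \ref{lem:grad} is a discrete form of Hamilton's gradient estimate \cite{Ham}.
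\end{remark}

Section 2 contains basic estimates and the identity for arrival times. In section 3 we prove the mean value inequality. Theorem \ref{thm:waves} is proved in section 4, and Theorem \ref{thm:main} in section 5.

\section{Preliminaries}
The letters $C,c,\alpha$ denote positive constants ($\alpha<1$) which may change from line to line. Unless stated otherwise they depend only on $N$, $m$ and $f$. We write $O(\ep^{a-})$ for a quantity which is $O(\ep^{a-\theta})$ for every $\theta>0$ as $\ep\to0$, and we define $O(R^{a+})$ similarly as $R\to\infty$. A quantity is {\it negligible} if it is smaller than every power of $\ep$, or of $1/R$.

\subsection{Basic properties}
Solutions are understood to be bounded nonnegative weak solutions. We use the following standard facts \cite{DF,dPV,Sacks,Vaz}. The Cauchy problem is well posed and the comparison principle holds. Solutions satisfy interior H\"older estimates depending only on their supremum, are continuous up to the initial time if the datum is continuous, and are smooth where positive.

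By \eqref{F}, every solution is at most $M$ after a finite time. Its pressure $v=\frac m{m-1}u^{m-1}$ then satisfies $v_t\leq(m-1)v\Delta v+|\nabla v|^2+Cv$. For small $c$, the function $ce^{(C+1)t}|x-x_1|^2$ is a supersolution for $0\leq t\leq1$. Hence, with a smaller $c$,
\begin{equation}\label{finite}
\left.\begin{array}{l}
u(\cdot,t)=0\mbox{ in }B_\varrho(x_1),\\
u^{m-1}\leq c\varrho^2\mbox{ in }B_\varrho(x_1)\times[t,t+1]
\end{array}\right\}
\ \Longrightarrow\ u(x_1,t+1)=0 .
\end{equation}
In particular, supports expand with bounded speed.

\begin{lem}\label{lem:scaling}
Let $u\leq M$ be a solution for $t\geq0$, and let $y'=\Lambda_-(y-y^m)$, $y(0)=y_0\in(0,1)$. Then $y(t)\,u\big(x,t-\Lambda_-^{-1}\log(y(t)/y_0)\big)$ is a subsolution. Moreover,
\begin{equation}\label{BC}
u_t\geq-\Lambda_-\big(e^{(m-1)\Lambda_-t}-1\big)^{-1}u .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{C}, $f-\Lambda_-u$ is a concave function of $u^m$ which vanishes at $0$. So
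\begin{equation}\label{concave}
f(x,yu)-y^mf(x,u)\geq\Lambda_-(y-y^m)u,\qquad 0\leq y\leq1,\ 0\leq u\leq M.
\end{equation}
The new time variable has derivative $y^{m-1}$, and the first assertion follows by substitution. The subsolution stays below $u$. Differentiating this inequality at $y_0=1$ gives \eqref{BC} in the sense of distributions.
\end{proof}

\begin{lem}\label{lem:steady}
There is exactly one steady state $\bar u\not\equiv0$ with values in $[0,M]$. It is positive and periodic. The solution starting from any nonzero stationary subsolution with values in $[0,M]$ increases to $\bar u$ locally uniformly.
\end{lem}

\begin{proof}
Let $\chi$ be the first Dirichlet eigenfunction of a ball, extended by zero. Since $r>0$, the functions $(\ep\chi)^{1/m}$, which we call bumps, are stationary subsolutions for all $\ep$ below a threshold depending only on the radius.

If $v\not\equiv0$ is a steady state, then $v^m$ is superharmonic where it is small, so $v>0$. Raising $\ep$ from $0$ in each unit ball gives $\inf v>0$. Any two such states thus satisfy $y_0v_1\leq v_2$ for some $y_0>0$, and Lemma \ref{lem:scaling} yields $v_1\leq v_2$. This proves uniqueness, and hence periodicity. A solution starting from a nonzero stationary subsolution, for instance a bump, increases to a nonzero steady state.
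\end{proof}

\subsection{Monotone solutions and their phases}
Let $\M$ be the set of solutions $U\not\equiv0$ which are nondecreasing in $t$, satisfy $U\leq\bar u$, and are of one of the following two kinds.
\begin{itemize}
\item {\it Entire}: $U$ is defined for all $t$, and vanishes on each bounded set for $t\ll-1$. We then put $d(x)=\infty$.
\item {\it Spreading}: $U$ starts at some time from a continuous compactly supported datum. We extend $U$ by zero to earlier times, and let $d(x)$ be the distance from $x$ to the initial support.
\end{itemize}
The strong maximum principle gives $U<\bar u$. It also gives $U_t>0$ wherever $U>0$ and $d>0$. Indeed, if $U_t(x,t)=0$, then $U(x,\cdot)$ would be constant backward in time as long as it is positive, and could never reach $0$. Put
$$
W=U^m,\qquad a=mU^{m-1},\qquad T(x,k)=\inf\{t: W(x,t)>k\}\quad(0\leq k<\bar u^m(x)).
$$
The {\it arrival time} $T$ is smooth where $k>0$ and $d>0$.

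\begin{lem}\label{lem:width}
Let $U\in\M$ and $d(x_0)\geq3$. The constants below do not depend on $U$ or $x_0$.
\begin{enumerate}[{\rm (i)}]
\item If $U(x_0,t_1)>0$ and $\varrho\leq1$, then $\sup_{B_\varrho(x_0)}U(\cdot,t_1)\geq\delta(\varrho)>0$.
\item For each $\delta>0$, we have $U\geq\bar u-\delta$ in $B_{1/\delta}(x_0)$ for $t\geq T(x_0,0)+C_\delta$.
\item If $U(x_0,t)\geq\delta$ and $t\leq T(x_0,0)+1/\delta$, then $U_t(x_0,t)\geq c_\delta>0$.
\item If $U_n\in\M$, $d_n(0)\to\infty$ and $T_n(0,0)$ is bounded, then a subsequence converges to an entire element of $\M$, locally uniformly in $x$ and uniformly in $t$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Suppose that $U\leq\delta$ in $B_\varrho(x_0)$ at time $t_1$, and hence at all earlier times. Let $\chi$ be the first eigenfunction of this ball. If $\delta$ is small, then $\frac d{dt}\int U\chi\geq c\int U\chi$ for $t<t_1$. By H\"older continuity,
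$$
U\leq C_\varrho(\delta e^{-cn})^\alpha\quad\mbox{ in }B_{\varrho/2}(x_0)\times(-\infty,t_1-n].
$$
At early times $U$ vanishes in $B_{\varrho/2}(x_0)$. By \eqref{finite}, the radius of a ball around $x_0$ on which $U$ vanishes decreases by at most $C_\varrho(\delta e^{-cn})^\alpha$ during $[t_1-n-1,t_1-n]$. For small $\delta$ these losses add up to less than $\varrho/4$, so $U(x_0,t_1)=0$.

(ii) By (i) and H\"older continuity, $U(\cdot,T(x_0,0)+1)$ lies above a bump located near $x_0$. The bump can be chosen from a fixed family which is finite modulo $\Z^N$. Now apply Lemma \ref{lem:steady}.

(iii) Normalize $T(x_0,0)=0$. The restrictions to $B_1(x_0)\times\R$ form a precompact family. Each limit is a nondecreasing local solution vanishing at $x_0$ for $t<0$, so its time derivative is positive wherever it is positive on this line.

(iv) This follows from (ii), \eqref{finite} and the H\"older estimates.
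\end{proof}

Fix $k_0>0$ with $3k_0<\min\bar u^m$. By the lemma, in the region $d\geq4$ the function $T$ has bounded oscillation on every set $B_1(x)\times[0,3k_0]$, and bounded derivatives of all orders for $k\in[k_0/10,3k_0]$.

Fix a smooth nonincreasing function $\omega$ on $[0,\infty)$ which is constant on $[0,k_0/2]$, vanishes on $[k_0,\infty)$, and has integral $1$. Let $\lambda\leq\min\{1,\Lambda_-/2\}$ be a positive number, to be chosen in subsection \ref{sub:iter}. With $I_j=j+[0,1)^N$, we define the {\it phase} $\Theta:\Z^N\to\R$ of $U$ by
$$
Z(j)=e^{-\lambda\Theta(j)}=\int_{I_j}\int_0^{k_0}\omega(k)e^{-\lambda T(x,k)}\,dk\,dx .
$$
Where $d$ is large, $\Theta$ is Lipschitz and $|T-\Theta(j)|\leq C$ on $I_j\times[0,3k_0]$, with constants independent of $\lambda$. Globally, $|\Theta(j)-\Theta(i)|\leq C|j-i|+C'$, where $C'=0$ for entire solutions and $C'$ depends on $U$ otherwise. Phases converge pointwise along the subsequences in Lemma \ref{lem:width}(iv).

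\subsection{An identity for two arrival times}
Let $U,\tilde U\in\M$. Objects attached to $\tilde U$ carry a tilde. Put
$$
b(x,k)=\nabla W(x,T(x,k)),\qquad \tau=\tilde T-T,\qquad Q=|\tilde b-b|^2\,T_k\tilde T_k .
$$
Note that $Q\geq0$ is symmetric in $U$ and $\tilde U$. We denote the time variable of $U$ by $s$, and set
$$
\LL\psi=\Delta\psi+a^{-1}\big(\psi_s+f_u(x,U)\psi\big)\qquad\mbox{in }\{U>0\}.
$$
Thus $a\LL$ is, up to sign, the adjoint of the linearization of \eqref{E} at $U$. The symbol $\iint$ stands for integration with respect to $dk\,dx$ over $0<k<\bar u^m(x)$, functions of $(x,s)$ being evaluated at $s=T(x,k)$. In these variables $a^{-1}=k^{1/m-1}/m$, which is integrable.

\begin{lem}\label{lem:id}
Let $\psi(x,s)$ have compact $x$-support in $\{d,\tilde d>4\}$ and vanish for large $s$. Suppose that $\psi$, $\psi_s$ and $\Delta\psi$ are locally bounded. Then, for every $\eta\in C^2(\R)$,
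\begin{equation}\label{id}
\iint\eta(\tau)\,\LL\psi=\iint\big(\eta''(\tau)\psi-\eta'(\tau)\psi_s\big)Q .
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:width}, $\tau$ is bounded on the support of the integrands. Assume first that $\psi$ is smooth. Put $g(x,k)=f(x,k^{1/m})$ and $\Gamma=|b|^2T_k$. Since $\nabla T=-bT_k$ and $W_s=1/T_k$, equation \eqref{E} becomes $\Delta T-\Gamma_k-gT_k+a^{-1}=0$. Hence
$$
\Delta\tau-(\tilde\Gamma-\Gamma)_k-g\tau_k=0 .
$$
We multiply by $\eta'(\tau)\psi(x,T(x,k))$ and integrate by parts over $\{k>\delta\}$. From $\nabla\tau=bT_k-\tilde b\tilde T_k$ one checks that
$$
|\nabla\tau|^2-(\tilde\Gamma-\Gamma)\tau_k=Q,\qquad
T_k\big(b\cdot\nabla\tau+\tilde\Gamma-\Gamma\big)=Q-T_k\,b\cdot(\nabla\tau+b\tau_k).
$$
Let $\bar\eta(x,s)=\eta(\tau(x,W(x,s)))$ and $\mathbf V=(-\psi_s\nabla W-W_s\nabla\psi,\ \nabla\psi\cdot\nabla W-g\psi)$. Using $dk=W_s\,ds$ we obtain
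$$
\iint_{k>\delta}(\eta''\psi-\eta'\psi_s)Q=\int_{W>\delta}\mathbf V\cdot\nabla_{x,s}\bar\eta\,ds\,dx+\int_{k=\delta}\eta'\psi(\tilde\Gamma-\Gamma)\,dx .
$$
By \eqref{E}, $\operatorname{div}_{x,s}\mathbf V=-W_s\LL\psi$. So the first term on the right equals
$$
\iint_{k>\delta}\eta\,\LL\psi+\int_{k=\delta}\eta\,(\psi_s\Gamma+g\psi)\,dx .
$$

We claim that the integrals over $\{k=\delta\}$ tend to $0$. Subtract from \eqref{E} the equation satisfied by $(U-\delta^{1/m})_+$, multiply by a cutoff $\chi(x)$, and integrate over a fixed long time interval. This gives
$$
\int\chi\,\Gamma(x,\delta)\,dx=\delta^{1/m}\!\int\chi\,dx-\int\big(\min\{W,\delta\}\Delta\chi+\chi f1_{\{W<\delta\}}\big)\,ds\,dx=O(\delta^{1/m}).
$$
The same holds for $\tilde\Gamma$, and the claim follows.

Taking $\eta(\tau)=\tau$ and $\psi$ nonincreasing in $s$, we see that $Q$ is integrable up to $k=0$. We can now let $\delta\to0$ for every smooth $\psi$. The general case follows by mollification and dominated convergence.
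\end{proof}

\section{A Mean Value Inequality for the Phase}
Let $\beta$ be the uniform distribution on $\{0,1\}^N$. In this section we prove the following result.

\begin{prop}\label{prop:mv}
Let $\lambda$ be small enough. To each $U\in\M$ and each $i\in\Z^N$ with $d(i)$ large one can associate probability vectors $(\hat q_{ij})_j$ and $q_{i\cdot}=\hat q_{i\cdot}*\beta$ on $\Z^N$, compatibly with translations by $\Z^N\times\R$, such that $q_{ij}\leq Ce^{-c_0|j-i|}$ for some $c_0>0$, and the following holds. Let $\tilde U\in\M$, let $d:=\min\{d(i),\tilde d(i)\}$ be large, and set
$$
h=\tilde\Theta-\Theta,\qquad \DD=1-\sum_jq_{ij}e^{-\lambda(h(j)-h(i))}.
$$
\begin{enumerate}[{\rm (i)}]
\item $\DD\geq-Ce^{-cd}$.
\item Let $\ep$ be small and $\ell=\log^2\ep\leq d/2$. Suppose that $|h(j)-h(i)|\leq\ep$ for $|j-i|\leq\ell$. Then
$$
\sum_j|q_{ij}-\tilde q_{ij}|\leq C\ep^\alpha,\qquad \DD=O(\ep^{2-}),\qquad |\DD-\tilde\DD|\leq C\ep^{2+\alpha},
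$$
where $\tilde\DD$ is defined by exchanging $U$ and $\tilde U$. Moreover, for each fixed $A$,
\begin{equation}\label{close}
|U(x,s+\Theta(i))-\tilde U(x,s+\tilde\Theta(i))|\leq C_A\ep^\alpha\quad\mbox{if }\ |x-i|,\ s\leq A|\log\ep| .
\end{equation}
\end{enumerate}
If $U$ or $\tilde U$ is a spreading solution, the constants in {\rm(i)} and {\rm(ii)} may depend on it, but not on $i$.
\end{prop}

The decay rate $c_0$ will be much larger than $\lambda$ times the Lipschitz constant of the phases. We apply Jensen's inequality to $\hat q$, and strict convexity of the exponential to $\beta$. Then (i) yields
\begin{equation}\label{sub}
\sum_jq_{ij}h(j)-h(i)\geq c\sum_j\hat q_{ij}\Big(\osc_{j+\{0,1\}^N}h\Big)^2-Ce^{-cd}.
\end{equation}
Under the hypothesis of (ii), Taylor's formula gives
\begin{equation}\label{harm}
\sum_jq_{ij}h(j)-h(i)=O(\ep^{2-}).
\end{equation}

\subsection{The adjoint equation in a ball}
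We shall construct test functions for \eqref{id} which are nonincreasing in $s$. Put $L=2+\Lambda_++2\max_{u\leq M}|f_u|$. By a {\it density} we mean a Borel function $\mu(x,s)$, compactly supported in $x$ and Lipschitz in $s$, such that $\|\mu\|_1:=\|\mu\|+\|\mu_s\|<\infty$, where
$$
\|\mu\|=\sum_j\sup_{I_j\times\R}|\mu|\,e^{L(s-\Theta(j))_+}.
$$
We use the two cones of densities
$$
\CC=\{\mu:\mu_s\leq0\},\qquad\CC^+=\{\mu\in\CC:\mu_s+L\mu\geq0\}.
$$
Their elements are nonnegative. We also set
$$
\nu(\mu)=\iint\mu\,e^{-\lambda T},\qquad \rho=e^{-\lambda\tau},\qquad\omega_j(x,s)=1_{I_j}(x)\,\omega(W(x,s)).
$$
Then $\omega_j\in\CC$, $\|\omega_j\|_1\leq C$, $\nu(\omega_j)=Z(j)$ and $\nu(\rho\,\omega_j)=\tilde Z(j)$.

Consider a cell where $d$ is large, and translate so that it is $I_0$ and $\Theta(0)=0$. Let $B=B_{3\sqrt N}(0)$. By Lemma \ref{lem:width} there is a constant $s_*$ such that
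$$
U=0\mbox{ in $B$ for }s\leq1-s_*,\qquad W\geq2k_0\mbox{ in $B$ for }s\geq s_*-1.
$$
By \eqref{finite}, $U$ solves \eqref{E} in all of $\R^N$ for $s\geq-s_*$. Let $\zeta=(9N-|x|^2)^3$ and $K=K_0\zeta^{-2/3}$ in $B$, with $K_0$ so large that $K\geq1$ and $K\zeta\geq2|\Delta\zeta|$.

\begin{lem}\label{lem:step}
There is a linear map $\mu\mapsto\phi=\sG\mu$, from densities supported in $I_0$ to functions on $B\times[-s_*,\infty)$, with the properties below. We write $\sR\mu$ for the function $K\phi$, extended by zero for $x\notin B$ and as a constant in $s$ for $s\leq-s_*$. All constants are independent of $\lambda$.
\begin{enumerate}[{\rm (i)}]
\item $|\phi|\leq C\|\mu\|\zeta e^{-Ls}$, $\ |\phi_s|\leq C\|\mu\|_1\zeta e^{-Ls}$, and
\begin{equation}\label{edge}
|\phi_s+(r(x)-\lambda)\phi|\leq C\|\mu\|_1U^\alpha e^{-Ls}.
\end{equation}
For $s\geq\frac12-s_*$, $\phi_s$ is $\alpha$-H\"older in $s$ with constant $C\|\mu\|_1$. If $\mu$ vanishes for $s\geq S$, so does $\phi$.
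\item Let $\pi(\mu)=\int\mu(x,s_*+3)\,dx$. If $\mu\in\CC$, then $-\phi_s\geq0$, and $-\phi_s\geq c\,\pi(\mu)$ in $[0,2]^N\times[-s_*,s_*]$. If $\mu\in\CC^+$, the same two bounds hold for $\phi_s+L\phi$, and
\begin{equation}\label{DF}
\sup\sR\mu\leq\delta\sup\mu+C_\delta\,\nu(\mu)\quad\mbox{ for every }\delta>0 .
\end{equation}
\item $\LL(e^{-\lambda s}\phi)=e^{-\lambda s}(\sR\mu-\mu)$ in $\{U>0\}$, and $\nu(\sR\mu)=\nu(\mu)$. If $\mu$ vanishes for large $s$, $\tilde d(0)$ is large and $F\in C^2(0,\infty)$, then
\begin{equation}\label{one-step}
\nu\big(F(\rho)(\sR\mu-\mu)\big)=\lambda\iint e^{-\lambda\tilde T}\big(\lambda\rho F''(\rho)\phi+F'(\rho)\phi_s\big)Q .
\end{equation}
\item Suppose that $\mu=0$ for $s\geq S$, $|\tilde\Theta(0)|\leq\ep$, and $|U-\tilde U|\leq\ep$ in $B$ for $s\leq S$. Then $|\sG\mu-\tilde\sG\mu|$ and $\|\sR\mu-\tilde\sR\mu\|$ are at most $C\ep^\alpha\|\mu\|_1$.
\end{enumerate}
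\end{lem}

\begin{proof}
Let $U^n$ be the solution starting at $s=-s_*$ from $\max\{U,1/n\}$. It is positive and nondecreasing in $s$, and it decreases to $U$ uniformly in $B\times[-s_*,\infty)$ as $n\to\infty$. In Steps 1--3 we write $U$ for $U^n$ with $n$ large. The constants there do not depend on $n$, unless we say so.

\step{Step 1. The equation for $\phi$ and for $\phi_s$.} Define
$$
\A\phi=\phi_s+a(\Delta\phi-K\phi)+(f_u(x,U)-\lambda)\phi,\qquad \sigma=\frac{a_s}{a}=(m-1)\frac{U_s}U\geq0 .
$$
We have $\A(\zeta e^{-Ls})\leq-\zeta e^{-Ls}$. Exhausting the domain, we obtain a solution of the backward problem
\begin{equation}\label{adj}
\A\phi=-a\mu\ \mbox{ in }B\times(-s_*,\infty),\qquad|\phi|\leq C\|\mu\|\zeta e^{-Ls}.
\end{equation}
Since $e^{-(L-1)s}$ is a supersolution, the maximum principle for $\A$ and for $\A-\sigma$ applies to all functions which are $O(\zeta^{1/3}e^{-Ls})$. In particular $\phi$ is unique, and vanishes for $s\geq S$ if $\mu$ does.

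Interior estimates on balls of radius comparable to $\operatorname{dist}(x,\partial B)$ give $\phi_s=O(\zeta^{1/3}e^{-Ls})$, with a constant depending on $n$. So the maximum principle applies to $\phi_s$. Dividing \eqref{adj} by $a$ and differentiating in $s$, we find
\begin{equation}\label{key}
(\A-\sigma)\phi_s=\sigma\big(\Lambda(x,U)-\lambda\big)\phi-a\mu_s .
\end{equation}
Comparison with $C\|\mu\|_1\zeta e^{-Ls}$ gives the bound on $\phi_s$ in (i).

\step{Step 2. Invariance of the cones.} Let $y=-\phi_s$ if $\mu\in\CC$, or $y=\phi_s+L\phi$ if $\mu\in\CC^+$. In both cases $\phi\geq0$, and \eqref{key} and \eqref{C} give
$$
(\A-\sigma)y\leq-c\,\sigma\phi .
$$
Hence $y\geq0$. Fix a ball $B'$ with $[0,2]^N\Subset B'\Subset B$. For $s\geq s_*-1$ the operator $\A$ is uniformly parabolic, with coefficients smooth and bounded on compact subsets of $B$. Also $\int\mu(x,s)dx\geq\pi(\mu)$ for $s\in[s_*+2,s_*+3]$. The lower bound for the Green function gives $\phi\geq c\,\pi(\mu)$ in $B'\times[s_*,s_*+1]$. Since $\phi_s\leq0$, the same holds in $B'\times[-s_*,s_*+1]$.

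Let $\chi$ be the first eigenfunction of $B'$, and put
$$
\underline y=\chi(x)\,e^{C_1(s-s_*)}\min\{1,s_*+1-s\},
$$
with $C_1$ large. By Lemma \ref{lem:width}(iii), $\sigma\geq c$ in $B'\times[s_*,s_*+1]$. Therefore $(\A-\sigma)\underline y\geq-C\sigma$ in $B'\times(-s_*,s_*+1)$. It follows that $y\geq c\,\pi(\mu)\underline y$, which gives the lower bounds in (ii).

\step{Step 3. Behavior where $U$ is small.} Let $\|\mu\|_1=1$. Fix $x_0\in B$ and put $y=\phi_s+(r(x_0)-\lambda)\phi$. Let $\theta\leq\min\{1,(m-1)/4\}$ be a H\"older exponent of $\Lambda$. By \eqref{adj} and \eqref{key},
$$
|(\A-\sigma)y|\leq Ce^{-Ls}\big[\sigma|x-x_0|^\theta+(1+\sigma)U^\theta\big].
$$
Since $U^\theta$ is a concave function of $W$, we have $a\Delta U^\theta\leq\theta U^{\theta-1}(U_s-f)$. Hence
$$
(\A-\sigma)(e^{-Ls}U^\theta)\leq-(1+\sigma/2)e^{-Ls}U^\theta .
$$
For $\delta\leq1$ we have $|x-x_0|^\theta\leq\delta^\theta+\delta^{-2}|x-x_0|^2$. So, for large $C_1$,
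$$
Ce^{-Ls}\big[\delta^\theta+\delta^{-2}(|x-x_0|^2+C_1U^\theta)\big]
$$
is a barrier for $\pm y$. Evaluating at $x_0$ and optimizing in $\delta$ proves \eqref{edge}.

Next let $\frac12-s_*\leq s<s'$ and $\delta\in(0,1)$. If $U(x,s')\leq\delta$ or $\zeta(x)\leq\delta$, the bounds already proved give $|\phi_s(x,s)-\phi_s(x,s')|\leq C(\delta^\alpha+s'-s)$. Otherwise, by H\"older continuity, $U$ and $\zeta$ change by at most a factor $2$ in a cylinder of size $c\delta^C$ around $(x,s')$. In this cylinder, rescaled interior estimates for \eqref{E} and \eqref{key} bound a H\"older norm of $\phi_s$ by $C\delta^{-C}$. Taking $\delta$ to be a small power of $s'-s$, we obtain the H\"older continuity in (i).

\step{Step 4. Stability and passage to the limit.} Let $\phi$ and $\tilde\phi$ solve \eqref{adj}, with the same $\mu$ and $\|\mu\|_1=1$, for two of the positive approximations. Suppose that these differ by at most $\ep$ wherever $\phi$ or $\tilde\phi$ is nonzero. By \eqref{edge},
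\begin{equation}\label{aD}
|a(\Delta\phi-K\phi+\mu)|\leq CU^\alpha e^{-Ls}.
\end{equation}
So if we replace $a$ by $\min\{a,\tilde a\}$ on both sides of \eqref{adj}, the error is at most
$$
C\min\{1,\ep/U\}U^\alpha e^{-Ls}\leq C\ep^\alpha e^{-Ls}.
$$
The same is true for $\tilde\phi$, and replacing $f_u(x,\tilde U)$ by $f_u(x,U)$ causes an error of the same type. The maximum principle gives $|\phi-\tilde\phi|\leq C\ep^\alpha e^{-Ls}$. Therefore
$$
K|\phi-\tilde\phi|\leq C\zeta^{-2/3}\min\{\ep^\alpha,\zeta\}e^{-Ls}\leq C\ep^{\alpha/3}e^{-Ls}.
$$
Thus the solutions $\phi^n$ corresponding to $U^n$ form a Cauchy sequence. We define $\sG\mu$ as its limit. By Step 3, $\phi^n_s$ converges too. All the estimates above pass to the limit, and (iv) follows.

\step{Step 5. Proof of {\rm(iii)} and \eqref{DF}.} From now on $U$ is the original solution. The extension of $\phi^n$ by zero has a bounded Laplacian. By \eqref{aD}, and since $U\leq U^n$,
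$$
a\big[e^{\lambda s}\LL(e^{-\lambda s}\phi^n)-K\phi^n+\mu\big]\to0\quad\mbox{ uniformly in }\{U>0\}.
$$
We apply Lemma \ref{lem:id} with $\psi=e^{-\lambda s}\phi^n$ and $\eta(\tau)=F(e^{-\lambda\tau})$, and let $n\to\infty$. This gives \eqref{one-step}. Taking $F=1$ and cutting off at large $s$ gives $\nu(\sR\mu)=\nu(\mu)$ for every $\mu$.

Let $\mu\in\CC^+$. Then $|\phi_s|\leq L\phi$, so at $s=s_*$ we have $-\Delta\phi+K\phi\leq\mu+C\phi$. By monotonicity in $s$, the $L^1$ norms of $\phi$ and $\mu$ at this time are at most $C\nu(\mu)$. The local maximum principle yields
$$
\sup\phi(\cdot,s_*)\leq C\nu(\mu)+C\|\mu(\cdot,s_*)\|_{L^N}\leq\delta\sup\mu+C_\delta\nu(\mu).
$$
Near $\partial B$ we have $-\Delta\phi+\frac12K\phi\leq0\leq-\Delta\zeta+\frac12K\zeta$. Hence $\phi\leq C\zeta\sup\phi(\cdot,s_*)$ at $s=s_*$. Since $\sR\mu\leq C\,\sR\mu(\cdot,s_*)$, we obtain \eqref{DF}.
\end{proof}

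\subsection{Splitting, and proof of Proposition \ref{prop:mv}(i)}\label{sub:iter}
For a density $\mu$ let $\mu_j=1_{I_j}\mu$. We apply Lemma \ref{lem:step} in each cell, and define $\sG\mu=\sum_j\sG\mu_j$ and $\sR\mu=\sum_j\sR\mu_j$. Let $\pi_j(\mu)$ be the number $\pi(\mu_j)$ computed in the cell $I_j$. For a small constant $\ep_0$, put
$$
\hat A_j(\mu)=\ep_0Z(j)\pi_j(\mu),\qquad A(\mu)=\hat A(\mu)*\beta,\qquad \sS\mu=\sR\mu-\sum_jA_j(\mu)\frac{\omega_j}{Z(j)} .
$$
The subtracted terms which contain $\pi_j(\mu)$ are supported in $j+[0,2]^N$. They vanish for $s\geq\Theta(j)+s_*$ and are constant for $s\leq\Theta(j)-s_*$. Together with their $s$-derivatives they are bounded by $C\ep_0\pi_j(\mu)$. By Lemma \ref{lem:step}(ii), the linear operator $\sS$ therefore preserves both $\CC$ and $\CC^+$.

The operator $\sS$ is bounded for $\|\cdot\|$ and for $\|\cdot\|_1$, and enlarges $x$-supports by a bounded amount. If $\mu\in\CC^+$, then $Z(j)\pi_j(\mu)\geq c\,\nu(\mu_j)$. Hence
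\begin{equation}\label{decay}
\nu(\sS\mu)\leq(1-c)\nu(\mu),\qquad\mu\in\CC^+ .
\end{equation}

Normalize $\Theta(i)=0$. Let $\mu\in\CC$ be supported in $I_i$, constant in $s$ for $s\leq-s_*$, zero for $s\geq S$, and such that $\|\mu\|_1\leq C$. The iterates $\mu^n=\sS^n\mu$ are defined for $n\leq n_*:=\lfloor cd\rfloor$, where possibly $n_*=\infty$. They lie in $\CC$ and vanish for $s\geq S$.

For large $C$, the density $\mu^+=C1_{I_i}\min\{1,e^{-L(s+s_*)}\}$ belongs to $\CC^+$, and $\mu^+-\mu\in\CC$. So $\sS^n\mu^+-\mu^n\in\CC$. By \eqref{DF} and \eqref{decay}, the numbers $y_n=\sum_j\sup_{I_j}\sS^n\mu^+$ satisfy
$$
y_{n+1}\leq\tfrac12y_n+Ce^{C\lambda n}(1-c)^n .
$$
No constant so far depends on $\lambda$. Thus, for all small $\lambda$, we have $y_n\leq Ce^{-cn}$ with $c$ independent of $\lambda$. Put $\phi^n=\sG\mu^n$. Since $-\phi^n_s\leq-(\sG\sS^n\mu^+)_s\leq L\,\sG\sS^n\mu^+$, we get
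\begin{equation}\label{exp-n}
\nu(\mu^n)+\sup\big(\mu^n+\phi^n+|\phi^n_s|\big)\leq Ce^{-cn}.
\end{equation}
Let $\Phi=\sum_{n<n_*}\phi^n$ and $A_j=\sum_{n<n_*}A_j(\mu^n)$. Then $\Phi\geq0$, $\Phi_s\leq0$, and
\begin{equation}\label{tails}
\Phi+|\Phi_s|\leq Ce^{-c_0|x-i|},\qquad A_j\leq Ce^{-c_0|j-i|},\qquad\sum_jA_j=\nu(\mu)-\nu(\mu^{n_*}),
\end{equation}
with $c_0$ independent of $\lambda$ and $S$.

We now fix $\lambda$. We take it so small that the finitely many factors of the form $e^{C\lambda n}$ or $e^{C\lambda|j-i|}$ met below are absorbed by \eqref{exp-n} and \eqref{tails}, and that
\begin{equation}\label{three-halves}
\nu\big(1_{I_j}\,2\omega(2k)\big)\leq\tfrac32Z(j).
\end{equation}
The latter is possible because $\int2\omega(2k)\,dk=1$.

Let $|\tilde\Theta(i)|\leq1$, and write $\langle F\rangle_j=\nu(F(\rho)\omega_j)/Z(j)$. We sum \eqref{one-step} over the cells and over $n<n_*$. This gives
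\begin{equation}\label{main-id}
\sum_jA_j\langle F\rangle_j-\nu(F(\rho)\mu)=\lambda\iint e^{-\lambda\tilde T}\big(\lambda\rho F''(\rho)\Phi+F'(\rho)\Phi_s\big)Q+O(e^{-cd}),
\end{equation}
both for $F(\rho)=\rho$ and for convex nonincreasing $F$ with $0\leq F\leq1$. The error term is $-\nu(F(\rho)\mu^{n_*})$, and is estimated by \eqref{exp-n}. When $n_*=\infty$ the integral converges by monotone convergence.

To define $q_{ij}$ we take $\mu=\omega_i$ and $n_*=\lfloor cd(i)\rfloor$, and normalize $(A_j)$ to have sum $1$. The vector $\hat q_{i\cdot}$ is obtained from the $\hat A_j$ in the same way. The normalization, and the use of $d$ in place of $d(i)$, change the sums below by $O(e^{-cd})$. Normalize also $\tilde\Theta(i)=0$. Since $\langle\rho\rangle_j=e^{-\lambda h(j)}$, formula \eqref{main-id} with $F(\rho)=\rho$ reads
\begin{equation}\label{deficit}
\DD=\lambda\iint e^{-\lambda\tilde T}(-\Phi_s)Q+O(e^{-cd}).
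\end{equation}
This proves (i). \qed

\subsection{Proof of Proposition \ref{prop:mv}(ii)}\label{sub:close}
Let $i=0$ and $\Theta(0)=\tilde\Theta(0)=0$. Fix $\theta\in(0,1/2)$ and put $\delta=\ep^{1-\theta}$. The errors $O(e^{-cd})$ are negligible, and so are the tails in \eqref{tails} at distances greater than $c\ell$. In Steps 1--3, when we work near a cell $I_j$, time is measured from $\Theta(j)$. A function of $(x,k)$ is regarded as a density by setting $k=W(x,s)$.

\step{Step 1. Intermediate levels.} Let $|j|\leq\ell/2$. Let $\mu(x,k)$ be supported in $I_j\times[0,2k_0]$, nonincreasing and $1$-Lipschitz in $k$, and constant for $k\leq k_0/8$. By \eqref{main-id} with $F(\rho)=\rho$,
$$
\iint\mu e^{-\lambda\tilde T}\geq\sum_lA_le^{-\lambda h(l)}-O(e^{-cd})\geq\iint\mu e^{-\lambda T}-C\ep .
$$
We exchange $U$ and $\tilde U$, and take differences of such functions $\mu$. For every $\xi$ supported in $I_j\times[k_0/8,2k_0]$ this gives
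$$
\Big|\iint\xi\,(e^{-\lambda\tilde T}-e^{-\lambda T})\Big|\leq C\ep\sup|\xi_k| .
$$
On these levels, $e^{-\lambda\tilde T}-e^{-\lambda T}$ has bounded derivatives of all orders. Convolving it with a kernel of width $\varrho$ which reproduces polynomials of degree less than $n$, we bound it by $C_n(\ep\varrho^{-N-2}+\varrho^n)$. Taking $n$ large and optimizing in $\varrho$, we obtain for small $\ep$
\begin{equation}\label{mid}
|\tau|\leq\delta\quad\mbox{ in }I_j\times[k_0/4,k_0],\qquad|j|\leq\ell/3 .
\end{equation}

\step{Step 2. The other levels.} Let $F(\rho)=(e^{-\lambda\delta}-\rho)_+$. By \eqref{main-id} and approximation,
\begin{equation}\label{Fsub}
\nu(F(\rho)\mu)\leq\sum_lA_l\langle F\rangle_l+O(e^{-cd}).
\end{equation}
First take $\mu=1_{I_j}2\omega(2k)$ with $|j|\leq\ell/3$. It equals $2\omega_j$ for $k\leq k_0/4$, while $F(\rho)=0$ for $k\in[k_0/4,k_0]$ by \eqref{mid}. Hence the left side of \eqref{Fsub} is at least $2\langle F\rangle_j$. By \eqref{three-halves}, $\sum_lA_l\leq3/2$. So $\langle F\rangle_j$ is at most $3/4$ times an average of the numbers $\langle F\rangle_l\in[0,1]$, with exponentially decaying weights, plus a negligible term. Iterating this $c\ell$ times, we find that $\langle F\rangle_j$ is negligible for $|j|\leq\ell/4$.

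Next take $\mu=1_{I_j}(e^{-Ls_+}-e^{-LS})_+$ with $|j|\leq\ell/5$, and let $S\to\infty$. By \eqref{Fsub}, $\nu(F(\rho)1_{I_j}e^{-Ls_+})$ is negligible. Now $F(\rho)\geq c\delta$ where $\tau>2\delta$. So for each $A$, the part of $\{\tau>2\delta,\ T\leq A|\log\ep|\}$ over $I_j$ has negligible measure. We exchange $U$ and $\tilde U$ and use H\"older's inequality for the weight $a^{-1}$. Since $A$ is arbitrary, it follows that
\begin{equation}\label{bad}
\iint_{x\in I_j,\ |\tau|>2\delta}e^{-\lambda\min\{T,\tilde T\}}a^{-1}\quad\mbox{is negligible for }|j|\leq\ell/5 .
\end{equation}
In particular, for $t_1\leq A|\log\ep|$,
$$
\int_{I_j}\int_{-\infty}^{t_1}|W-\tilde W|\,ds\,dx=\iint_{x\in I_j}\big|\min\{T,t_1\}-\min\{\tilde T,t_1\}\big|\leq C_A\delta .
$$
Together with H\"older continuity, this proves \eqref{close}.

\step{Step 3. The size of $Q$.} Let $\mathcal E_j$ be the measure $e^{-\lambda(T+\tilde T)}Q\,dk\,dx$ restricted to $x\in I_j$. In Lemma \ref{lem:id} we take $\eta(\tau)=F(e^{-\lambda\tau})$ with $F$ convex and nonincreasing. As $\psi$ we take $\chi(x)e^{-2\lambda s}$, where $\chi$ is a cutoff equal to $1$ on $I_j$, multiplied by a nonincreasing cutoff in $s$ which we then remove. This gives
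$$
\int\big(\rho F''(\rho)+|F'(\rho)|\big)\,d\mathcal E_j\leq C\iint_{x\in\operatorname{supp}\chi}|F(\rho)|\,e^{-2\lambda T}a^{-1}.
$$
The choice $F(\rho)=-\rho$ shows that $\mathcal E_j$ has mass at most $Ce^{-\lambda h(j)}$, for every $j$ at which $d$ and $\tilde d$ are large. For $|j|\leq\ell/6$ we choose $F(\rho)=(e^{3\lambda\delta}-\rho)_+^2$, and then $F(\rho)=(e^{-2\lambda\delta}-\rho)_+^2$. Using \eqref{bad} and the symmetry of $\mathcal E_j$ in $U$ and $\tilde U$, we get
\begin{equation}\label{energy}
\mathcal E_j(|\tau|<3\delta)\leq C\delta^2,\qquad\mathcal E_j(|\tau|\geq3\delta)\ \mbox{ is negligible}.
\end{equation}

\step{Step 4. Comparison of the two constructions.} Let $\mu^n=\sS^n\omega_0$ and $\tilde\mu^n=\tilde\sS^n\tilde\omega_0$. They vanish for $s\geq s_*$, and their $\|\cdot\|_1$ norms are at most $C^{n+1}$. We write
$$
\mu^{n+1}-\tilde\mu^{n+1}=(\sS-\tilde\sS)\mu^n+\tilde\sS(\mu^n-\tilde\mu^n).
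$$
By \eqref{close} and Lemma \ref{lem:step}(iv), induction gives, for $n\leq|\log\ep|$,
$$
\|\mu^n-\tilde\mu^n\|+\sup|\phi^n-\tilde\phi^n|\leq C^{n+1}\ep^\alpha .
$$
The derivatives $\phi^n_s$ and $\tilde\phi^n_s$ are H\"older in $s$ with constants $C^{n+1}$. By interpolation in $s$, we have $|\phi_s^n(x,T)-\tilde\phi^n_s(x,\tilde T)|\leq C^{n+1}\ep^\alpha$ where $|\tau|<3\delta$, with a smaller $\alpha$. We use these bounds for $n\leq c|\log\ep|$, and \eqref{exp-n} for larger $n$. The result is
\begin{equation}\label{Phi-close}
\sum_j|q_{0j}-\tilde q_{0j}|\leq C\ep^\alpha,\qquad|\Phi_s(x,T)-\tilde\Phi_s(x,\tilde T)|\leq C\ep^\alpha\ \mbox{ where }|\tau|<3\delta,
\end{equation}
with $\alpha$ independent of $\theta$.

By \eqref{deficit}, up to negligible errors, $\DD$ and $\tilde\DD$ are the integrals of $-\lambda e^{\lambda T}\Phi_s(x,T)$ and $-\lambda e^{\lambda\tilde T}\tilde\Phi_s(x,\tilde T)$ with respect to the {\it same} measure $e^{-\lambda(T+\tilde T)}Q\,dk\,dx$. Both integrands are bounded by $Ce^{-c_0|x|}$, because $\Phi$ and $\tilde\Phi$ vanish for $s\geq s_*$. Hence \eqref{energy} and \eqref{Phi-close} give $|\DD|\leq C\delta^2$ and
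$$
|\DD-\tilde\DD|\leq C\delta^2\sum_je^{C\lambda|j|}\min\{\ep^\alpha,e^{-c_0|j|}\}\leq C\delta^2\ep^{\alpha/2}.
$$
As $\theta$ is arbitrarily small, the proof is complete. \qed

\section{Periodic Traveling Sharp Waves and the Wulff Shape}
We write $D_l\Theta(j)=\Theta(j+l)-\Theta(j)$, and denote by $e_1,\dots,e_N$ the standard basis. The {\it chain of $U$} is the Markov chain $X_n$ with transition probabilities $q_{ij}$. We realize each step by first choosing $\hat X_{n+1}$ according to $\hat q$, and then choosing $X_{n+1}$ uniformly in the cube $\hat X_{n+1}+\{0,1\}^N$.

\subsection{Existence and uniqueness}
Letting $\ep\to0$ in \eqref{close}, we see that
\begin{equation}\label{rigid}
\mbox{an entire element of $\M$ is determined by its phase.}
\end{equation}

\begin{lem}\label{lem:concave}
If $U\in\M$ is entire, then $\Theta(i+l)+\Theta(i-l)\leq2\Theta(i)$ for all $i,l\in\Z^N$.
\end{lem}

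\begin{proof}
Start the chain of $U$ at $i$, and apply \eqref{sub} with $\tilde U=U(\cdot+l,\cdot)$. It shows that $D_l\Theta(X_n)$ is a bounded submartingale, and that
$$
\sum_n\EE\Big(\osc_{\hat X_n+\{0,1\}^N}D_l\Theta\Big)^2<\infty .
$$
So almost surely, for all $l$ and $\iota$,
$$
D_{e_\iota}\Theta(\hat X_n+l)-D_{e_\iota}\Theta(\hat X_n)=D_{e_\iota}D_l\Theta(\hat X_n)\to0 .
$$
Thus $\Theta$ is asymptotically affine on bounded neighborhoods of $X_n$. The bounded submartingale $(D_l\Theta+D_{-l}\Theta)(X_n)$ therefore tends to $0$, and its initial value is nonpositive.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:waves}}(i). Fix $e\in S^{N-1}$. Let $u\in\M$ be a spreading solution, for instance one starting from a bump. Its phase tends to infinity with $|j|$ and grows at most linearly. Let $j_n$ minimize
$$
\Theta(j)+n^{-1/2}(n-e\cdot j)_+^2 .
$$
The minimum is at most $Cn$, so $e\cdot j_n\geq n-Cn^{3/4}$ and $|j_n|\to\infty$. With $a_n=2n^{-1/2}(n-e\cdot j_n)_+$, minimality gives
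$$
\Theta(j_n+l)-\Theta(j_n)\geq a_n\,e\cdot l-n^{-1/2}|l|^2 .
$$
In particular $a_n$ is bounded. Along a subsequence, $a_ne\to p$, and $u(\cdot+j_n,\cdot+\Theta(j_n))$ converges to an entire $U\in\M$. The phase of $U$ vanishes at $0$ and lies above $p\cdot l$. By Lemma \ref{lem:concave} it equals $p\cdot l$. By \eqref{rigid}, $U(x+j,t+p\cdot j)=U(x,t)$.

If $p=0$, then $U$ would vanish in all of $\R^N$ at some time, and hence identically. So $p$ is a positive multiple of $e$. By Lemma \ref{lem:width}, $U$ is a sharp wave and tends to $\bar u$ as $t-p\cdot x\to\infty$.

Conversely, every sharp wave is nondecreasing in $t$, as we see by sending the initial time to $-\infty$ in \eqref{BC}. So it belongs to $\M$, and its phase is $p\cdot j$ plus a constant. By \eqref{rigid} there is at most one wave $U_p$ with slope $p$ and $\Theta(0)=0$. Let $\Sigma$ be the set of all slopes. By Lemma \ref{lem:width}(iv) and uniqueness, $\Sigma$ is compact and $p\mapsto U_p$ is continuous, locally uniformly in $x$ and uniformly in $t$.

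The chain of $U_p$ is a random walk. Denote its step by $J_p$, and put $v_p=-\EE J_p$. Applying \eqref{sub} to $U_p$ and $U_{\tilde p}$ gives
\begin{equation}\label{convex}
v_p\cdot(p-\tilde p)\geq c|p-\tilde p|^2,\qquad p,\tilde p\in\Sigma .
\end{equation}
Hence $v_p\neq0$, and $\Sigma$ lies on the boundary of its convex hull $\mathcal K$. Since $\Sigma$ meets every ray from the origin, $0$ is an interior point of $\mathcal K$, and $\Sigma=\partial\mathcal K$ meets each ray exactly once. This proves the uniqueness of the speed. \qed

\subsection{Regularity of the Wulff shape}
{\it Proof of Theorem \ref{thm:waves}}(ii). We apply Proposition \ref{prop:mv}(ii) to $U_p$ and $U_{\tilde p}$, with $\ep=|p-\tilde p|^{1-\theta}$. First, the law of $J_p$ is H\"older continuous in $p$. Because of the uniform exponential tails, so are its moments. By \eqref{convex}, $v_p$ is an outer normal to $\mathcal K$ at $p$. It is continuous and nonzero, so $\Sigma$ is of class $C^1$. Next,
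$$
\DD=\lambda\,v_p\cdot(p-\tilde p)-\tfrac12\lambda^2\,\EE\big((\tilde p-p)\cdot J_p\big)^2+O(|p-\tilde p|^3).
$$
The quadratic terms in $\DD$ and $\tilde\DD$ differ by $O(|p-\tilde p|^{2+\alpha})$. Therefore
\begin{equation}\label{symm}
v_p\cdot(p-\tilde p)=O(|p-\tilde p|^{2-}),\qquad v_p\cdot(p-\tilde p)-v_{\tilde p}\cdot(\tilde p-p)=O(|p-\tilde p|^{2+\alpha}).
\end{equation}

In suitable coordinates $\Sigma$ is locally a graph $p=(y,-G(y))$ with $G$ convex, and $v_p=\varsigma(y)(\nabla G(y),1)$ with $\varsigma$ positive and H\"older continuous. Then
$$
v_p\cdot(p-\tilde p)=\varsigma(y)\big[G(\tilde y)-G(y)-\nabla G(y)\cdot(\tilde y-y)\big].
$$
So \eqref{symm} says that the trapezoid rule is accurate beyond second order:
$$
G(\tilde y)-G(y)=\tfrac12\big(\nabla G(y)+\nabla G(\tilde y)\big)\cdot(\tilde y-y)+O(|\tilde y-y|^{2+\alpha}).
$$
Put $G_n=G(y+nz)$ and $G_n'=z\cdot\nabla G(y+nz)$. Comparing the rule on $[n,n+1]$ and $[n+1,n+2]$ with the rule on $[n,n+2]$, we get $G_n'-2G'_{n+1}+G'_{n+2}=O(|z|^{2+\alpha})$. Using the rule once more,
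$$
G_3-3G_2+3G_1-G_0=\tfrac12\sum_{n=0}^1(G_n'-2G'_{n+1}+G'_{n+2})+O(|z|^{2+\alpha})=O(|z|^{2+\alpha}).
$$
A continuous function whose third differences are uniformly $O(|z|^{2+\alpha})$, with $0<\alpha<1$, is locally of class $C^{2,\alpha}$ \cite{Tri}. So $G\in C^{2,\alpha}$, and $D^2G\geq c$ by \eqref{convex}.

Finally, $\gamma$ is the support function of $\mathcal K$, and $\nabla\gamma$ is the inverse of the Gauss map of $\Sigma$. This gives the remaining assertions. \qed

\medskip
For later use we record that
\begin{equation}\label{dual}
\nabla\gamma(v_p)=p,\qquad p\cdot v_p=\gamma(v_p)\geq c,\qquad v_{\nabla\gamma(x)}\mbox{ is a positive multiple of }x .
\end{equation}

\section{Asymptotic Behavior of Spreading Solutions}
In the first two subsections, $u\in\M$ is a fixed spreading solution with phase $\Theta$, and constants may depend on $u$. We put $\Xi=\Theta-\gamma$, and write $R=|i|$ for a large point $i\in\Z^N$.

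\subsection{A priori estimates for the phase}
\begin{lem}\label{lem:log}
$-C\leq\Xi(i)\leq C\log R$.
\end{lem}

\begin{proof}
The initial datum of $u$ has compact support and lies strictly below $\bar u$. By Lemma \ref{lem:width}(ii), $u\leq U_p(\cdot,\cdot+C)$ for all $p\in\Sigma$. This gives the lower bound.

Let $p=\nabla\gamma(i)$ and $J=J_p$. We apply \eqref{sub} with $U=U_p$ and $\tilde U=u$. Since $\gamma(i+J)\leq\gamma(i)+p\cdot J+C|J|^2/R$, we get $\EE\,\Xi(i+J)\geq\Xi(i)-C/R$. By \eqref{dual}, for large $R$,
$$
\EE\log(1+\gamma(i+J))\leq\log(1+\gamma(i))-c/R,\qquad\EE\,\gamma^2(i+J)\leq\gamma^2(i).
$$
Hence, for large $A$ and any $\delta>0$, the function $\Xi-A\log(1+\gamma)-\delta\gamma^2$ attains its maximum in a bounded set independent of $\delta$. Now let $\delta\to0$.
\end{proof}

Let $P(i)=(D_{e_1}\Theta(i),\dots,D_{e_N}\Theta(i))$, and let $p(i)$ be a point of $\Sigma$ nearest to $P(i)$.

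\begin{lem}\label{lem:grad}
For $e,e'\in\{\pm e_1,\dots,\pm e_N\}$,
$$
P(i)-\nabla\gamma(i)=O(R^{-1/2+}),\quad D_eD_{e'}\Theta(i)=O(R^{-1+}),\quad P(i)-p(i)=O(R^{-1+}).
$$
\end{lem}

\begin{proof}
Let $p=\nabla\gamma(i)$, $h(j)=\Theta(j)-p\cdot j$ and $n_1=\lfloor c_1R\rfloor$, with $c_1$ small. By Lemma \ref{lem:log}, $h\geq-C$ everywhere and $h(i)\leq C\log R$.

\step{Step 1. First differences.} Start the chain $X_n$ of $u$ at $i$, and stop it when it leaves $B_{R/2}(i)$. This happens before time $n_1$ with probability $O(e^{-cR})$. We omit errors of this size. Let $O_n$ be the oscillation of $h$ on $\hat X_n+\{0,1\}^N$. By \eqref{sub} with $U=u$ and $\tilde U=U_p$,
$$
c\sum_{n=1}^{n_1}\EE\,O_n^2\leq h(i)-\EE\,h(X_{n_1})\leq C\log R .
$$
By \eqref{sub} with $\tilde U=u(\cdot+e,\cdot)$, the sequence $G_n=(D_eh(X_n))_+$ is a bounded submartingale. Let $\bar G_n=\EE[G_{n+1}|X_n]\geq G_n$.

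With conditional probability $1/2$, the point $X_{n+1}+e$ also lies in $\hat X_{n+1}+\{0,1\}^N$. In that case $\bar G_n\leq O_{n+1}+|G_{n+1}-\bar G_n|$. Hence
$$
\tfrac14\EE\,\bar G_n^2\leq\EE\,O_{n+1}^2+\EE(G_{n+1}-\bar G_n)^2\leq\EE\,O_{n+1}^2+\EE\,G_{n+1}^2-\EE\,G_n^2 .
$$
We sum over $n<n_1$ and use $\EE\,\bar G_n\geq G_0$. This gives $n_1G_0^2\leq C\log R$. Applying this bound also at $i+e$ in the direction $-e$, we obtain the first estimate.

\step{Step 2. Second differences.} Let $\mathsf Ph(j)=\EE\,h(j+J_p)$. By \eqref{dual}, the walk with steps $J_p$ started at $i$ moves on average toward the origin. Up to time $n_1$ it stays within $R^{1/2}\log R$ of the segment $[i/2,i]$, except on an event of negligible probability.

Consider the tube of radius $2R^{1/2}\log R$ around this segment. There $h=O(R^{0+})$ by Lemma \ref{lem:log}, and $D_eh=O(R^{-1/2+})$ by Step 1. By \eqref{harm} with $U=U_p$ and $\tilde U=u$, we have $\mathsf Ph-h=O(R^{-1+})$ in the tube. Now
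$$
h=\mathsf P^{n_1}h-\sum_{n<n_1}\mathsf P^n(\mathsf Ph-h).
$$
The kernel of $\mathsf P^n$ has the product of binomial distributions $\beta^{*n}$ as a convolution factor. So its second differences have $\ell^1$ norm at most $C/(n+1)$. Applying $D_eD_{e'}$ at $i$ gives the second estimate.

By Taylor's formula, the relation $(\mathsf Ph-h)(i)=O(R^{-1+})$ now becomes $v_p\cdot(P(i)-p)=O(R^{-1+})$. So $P(i)$ is within $O(R^{-1+})$ of the tangent plane of $\Sigma$ at $p$, and within $O(R^{-1/2+})$ of $p$. Since $\Sigma\in C^2$, the third estimate follows.
\end{proof}

\subsection{Expansion of the phase}
Define
\begin{equation}\label{kappa-def}
\kappa(\xi)=\tfrac12\,\EE\big[D^2\gamma(v_p)J_p\cdot J_p\big],\qquad p=\nabla\gamma(\xi),\quad\xi\in S^{N-1}.
\end{equation}
This function is H\"older continuous and does not depend on $u$.

\begin{prop}\label{prop:phase}
There is $t^*\in C(S^{N-1})$ such that
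$$
\Theta(i)=\gamma(i)+\kappa(\hat\imath)\log\gamma(i)+t^*(\hat\imath)+O(|i|^{-\alpha}).
$$
\end{prop}

\begin{proof}
Let $|j|$ be comparable to $R$, and let $J=J_{p(j)}$. By Lemma \ref{lem:grad}, we can apply \eqref{harm} with $U=U_{p(j)}$, $\tilde U=u$ and $\ep=R^{-1+\theta}$ for any $\theta>0$, both at $j$ and at its neighbors. This gives
\begin{equation}\label{mart}
\EE\,\Theta(j+J)-\Theta(j)=p(j)\cdot\EE J+O(R^{-2+}),\qquad\EE\,P(j+J)=P(j)+O(R^{-2+}).
\end{equation}

Let $Y_n$ be the chain which starts at $i$ and jumps from $j$ to $j+J_{p(j)}$. For $\varrho\in[\gamma(i)/2,\gamma(i)]$, let $n_\varrho$ be the first time at which $\gamma(Y_n)\leq\varrho$. The increments of $\gamma(Y_n)$ have exponential tails and conditional mean at most $-c$. So, outside an event of negligible probability, $n_\varrho\leq CR$, and up to that time $\gamma(Y_n)\leq2\gamma(i)$ and all jumps are shorter than $\log^2R$. We stop the chain as soon as one of these conditions fails, and omit the negligible contribution of this event.

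\step{Step 1. Improved gradient estimate.} Let $V$ be the gradient of the Minkowski functional of $\mathcal K$. It is $C^{1,\alpha}$ near $\Sigma$, and
$$
V(p)=v_p/\gamma(v_p),\qquad V(\nabla\gamma(x))=x/\gamma(x).
$$
We estimate the vector $z(j)=j-\gamma(j)V(p(j))$. Let $V_R$ be a symmetric mollification of $V$ at scale $R^{-1/2}$. Then
$$
|V_R-V|\leq CR^{-(1+\alpha)/2},\qquad|DV_R|\leq C,\qquad|D^2V_R|\leq CR^{(1-\alpha)/2}.
$$
So $z_R(j)=j-\gamma(j)V_R(P(j))$ differs from $z(j)$ by $O(R^{(1-\alpha)/2})$.

Let $v=v_{p(j)}$. Both $p(j)$ and $\nabla\gamma(j)$ lie on $\Sigma$, and $v$ is normal to $\Sigma$ at $p(j)$. Hence
\begin{equation}\label{tangent}
v\cdot(p(j)-\nabla\gamma(j))=O(|p(j)-\nabla\gamma(j)|^2).
\end{equation}
Together with Lemma \ref{lem:grad}, this gives $\EE\,\gamma(j+J)-\gamma(j)=-\gamma(v)+O(R^{-1+})$. By \eqref{mart} and Lemma \ref{lem:grad},
$$
\EE\,V_R(P(j+J))-V_R(P(j))=O(R^{-2+(1-\alpha)/2+}).
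$$
The product of the increments of $\gamma$ and of $V_R(P)$ has mean $O(R^{-1+})$. Since $\EE J=-\gamma(v)V(p(j))$, the leading terms cancel in the drift of $z_R$, and
$$
\EE\,z_R(j+J)-z_R(j)=O(R^{-(1+\alpha)/2+}).
$$
Optional stopping with $\varrho=\gamma(i)/2$ yields $z(i)=\EE\,z(Y_{n_\varrho})+O(R^{(1-\alpha)/2+})$. Summing over dyadic scales, we get $z(i)=O(R^{(1-\alpha)/2+})$. Now $\nabla\gamma(V(p))=p$ on $\Sigma$, so $|p(i)-\nabla\gamma(i)|\leq C|z(i)|/R$. After decreasing $\alpha$, we conclude that
\begin{equation}\label{improved}
|p(i)-\nabla\gamma(i)|+|D_e\Xi(i)|\leq CR^{-1/2-\alpha}.
\end{equation}

\step{Step 2. Integration along rays.} Let now $v=v_{\nabla\gamma(j)}$. By homogeneity and \eqref{dual}, $D^2\gamma(j)=D^2\gamma(v)\gamma(v)/\gamma(j)$. We use \eqref{mart}, \eqref{tangent}, \eqref{improved}, Taylor's formula for $\gamma\in C^{2,\alpha}$, and the H\"older dependence of the moments of $J_p$ on $p$. They give
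\begin{align*}
\EE\,\Xi(j+J)-\Xi(j)&=-\kappa(\hat\jmath)\,\gamma(v)/\gamma(j)+O(R^{-1-\alpha}),\\
\EE\log(1+\gamma(j+J))-\log(1+\gamma(j))&=-\gamma(v)/\gamma(j)+O(R^{-1-\alpha}).
\end{align*}
So the drift of $\Xi-\kappa(\hat\imath)\log(1+\gamma)$ at $j$ is $O(R^{-1}|\hat\jmath-\hat\imath|^\alpha+R^{-1-\alpha})$.

By \eqref{mart}, $P(Y_n)$ is a martingale up to a drift $O(R^{-2+})$, and its increments are $O(R^{-1+})$. Doob's inequality and Lemma \ref{lem:grad} give
$$
\EE\max_{n\leq n_\varrho}\big|Y_n/|Y_n|-\hat\imath\big|=O(R^{-1/2+}),\qquad\EE\big|Y_{n_\varrho}-\varrho\,i/\gamma(i)\big|=O(R^{1/2+}).
$$
Extend $\Xi$ to $\R^N$ by multilinear interpolation. By optional stopping and \eqref{improved},
$$
\Xi(i)-\kappa(\hat\imath)\log\gamma(i)=\Xi\big(\varrho\,i/\gamma(i)\big)-\kappa(\hat\imath)\log\varrho+O(R^{-\alpha}).
$$
Thus the continuous function $S(x)=\Xi(x)-\kappa(\hat x)\log\gamma(x)$ satisfies $|S(x)-S(\varsigma x)|\leq C|x|^{-\alpha}$ for $\varsigma\in[1/2,1]$. This holds first at lattice points, and then for all large $x$ by \eqref{improved}. Summing over dyadic scales, we see that $S(\varrho\xi)$ converges as $\varrho\to\infty$, uniformly in $\xi\in S^{N-1}$ and with the stated rate.
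\end{proof}

\subsection{Convergence to the sharp waves}
{\it Proof of Theorem \ref{thm:main}}(i)--(iii).

\step{Step 1. Monotone solutions.} Let $u\in\M$. Suppose that $|x_n|\to\infty$, $x_n\in I_{j_n}$ and $\hat x_n\to\xi$. By Proposition \ref{prop:phase} and Lemma \ref{lem:grad}, every limit of $u(\cdot+j_n,\cdot+\Theta(j_n))$ has phase $\nabla\gamma(\xi)\cdot j$. By \eqref{rigid} it is $U_{\nabla\gamma(\xi)}$. Also $\nabla\gamma(x_n)\cdot j_n=\gamma(j_n)+o(1)$. By the periodicity of $U_p$ and its continuity in $p$,
$$
\sup_t\big|u(x,t)-U_{\nabla\gamma(x)}\big(x,t-\kappa(\hat x)\log\gamma(x)-t^*(\hat x)\big)\big|\to0\quad\mbox{as }|x|\to\infty .
$$
Now let $t\to\infty$. Where $|\gamma(x)-t|\leq\sqrt t$, we can replace $\log\gamma(x)$ by $\log t$. Where $\gamma(x)>t+\sqrt t$, both $u$ and $u^*$ vanish. Where $\gamma(x)<t-\sqrt t$, both tend to $\bar u$ uniformly, by Lemma \ref{lem:width}(ii) and Lemma \ref{lem:steady}. This proves (i). Assertion (iii) follows from Proposition \ref{prop:phase}, since $T(x,0)-\Theta(j)$ is bounded for $x\in I_j$.

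\step{Step 2. General solutions.} Fix $y_0\in(0,1)$. For large $t_0$ we have $u(\cdot,t_0)\leq M$, and \eqref{BC} gives
$$
\Delta u^m+f(x,u)\geq-\Lambda_-(y_0-y_0^m)u\quad\mbox{ at }t=t_0 .
$$
By \eqref{concave}, $y_0u(\cdot,t_0)$ is then a stationary subsolution. It is continuous, compactly supported and nonzero. So the solution $\underline u$ starting from it at time $t_0$ belongs to $\M$. Put $\varsigma=\Lambda_-^{-1}\log(1/y_0)$. By comparison and Lemma \ref{lem:scaling},
\begin{equation}\label{sandwich}
\underline u(x,t)\leq u(x,t)\leq(1+o(1))\,\underline u(x,t+\varsigma)\quad\mbox{ as }t\to\infty,
\end{equation}
uniformly in $x$. This proves (iii).

Let $t^*_{y_0}$ be the shift of $\underline u$ given by Step 1. The waves are strictly increasing where they are positive. So \eqref{sandwich}, written for two values $y_0$ and $y_0'$, gives $|t^*_{y_0}-t^*_{y_0'}|\leq\max\{\varsigma,\varsigma'\}$. Hence $t^*_{y_0}$ converges uniformly to a continuous function $t^*$ as $y_0\to1$, and (i) follows from \eqref{sandwich}.

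\step{Step 3. Positivity sets.} Fix $\varrho\leq1$. For large $t$, both $u$ and $u^*$ are positive where $\gamma(x)\leq t/2$, so let $\gamma(x)>t/2$. Suppose that $u(x,t)>0$. Then $\underline u(x,t+\varsigma)>0$. By Lemma \ref{lem:width}(i), $u(x',t+\varsigma)\geq\delta(\varrho)$ for some $x'\in\overline{B_\varrho(x)}$. If $\varsigma$ is small, H\"older continuity gives $u(x',t)\geq\delta(\varrho)/2$. By (i), $u^*(x',t)>0$ for large $t$.

Conversely, suppose that $u^*(x,t)>0$. We apply Lemma \ref{lem:width}(i) to $U_{\nabla\gamma(x)}$. The slope, and the phase of the wave near $x$, change by $o(1)$ when $x$ is replaced by a point of $\overline{B_\varrho(x)}$. So $u^*(x',t)\geq\delta(\varrho)/2$ for some $x'\in\overline{B_\varrho(x)}$, and then $u(x',t)>0$ by (i). This proves (ii). \qed

\subsection{The logarithmic coefficient}
{\it Proof of \eqref{kappa-bounds}.} Fix $p\in\Sigma$ and let $U=U_p$. Let $\Phi$ be the function constructed in subsection \ref{sub:iter} from $\mu=\omega_0$. Put
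$$
\psi=e^{-\lambda s}\Phi,\qquad\Psi(x,s)=\sum_j\psi(x+j,s+p\cdot j).
$$

\step{Step 1. The periodic adjoint solution.} Recall that $\Phi=0$ for $s\geq s_*$. By \eqref{tails}, the series converges in $\{U>0\}$, and $\Psi+|\Psi_s|\leq Ce^{-c(s-p\cdot x)}$ there. By Lemma \ref{lem:step}(iii),
$$
\LL\psi=e^{-\lambda s}\Big(\sum_jq_{0j}\frac{\omega_j}{Z(j)}-\omega_0\Big).
$$
Summing the translates gives $\LL\Psi=0$. So $\Psi$ is smooth in $\{U>0\}$. As in \eqref{key}, $a\LL\Psi_s=\sigma(\Psi_s+\Lambda\Psi)$.

Some $\pi_j(\mu^n)$ is positive, so Lemma \ref{lem:step}(ii) gives $\Psi\geq c$ where $0<W\leq k_0$. By \eqref{edge} and \eqref{exp-n}, $\Psi_s+r\Psi\to0$ uniformly as $U\to0$. For $\delta>0$, let $y$ be either of the functions
$$
-\Psi_s-(\Lambda_++\delta)\Psi,\qquad\Psi_s+(\Lambda_--\delta)\Psi .
$$
Then $y_+$ vanishes where $U$ is small, and $a\LL y_+\geq\sigma y_+$ by Kato's inequality. We multiply by $U_s$, which solves the linearization of \eqref{E}, and integrate over $\R^{N+1}$ modulo the translations $(j,p\cdot j)$. The left side gives $0$, so $y_+=0$. Hence
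\begin{equation}\label{Psi}
\Lambda_-\Psi\leq-\Psi_s\leq\Lambda_+\Psi .
\end{equation}

\step{Step 2. Curvature and covariance.} Let $\tilde U=U_{\tilde p}$ with $\tilde p\to p$, and put $X=(\tilde p-p)\cdot J_p$. We use subsection \ref{sub:close} with $\ep=|p-\tilde p|^{1-\theta}$, $\delta=\ep^{1-\theta}$ and $\theta$ small. Since $T\leq s_*$ on the supports of all the $\mu^n$, formula \eqref{main-id} holds for $F(\rho)=\rho^l$ with $l=1$ and $l=2$. It reads
$$
\langle\rho^l\rangle_0\big(\EE e^{-l\lambda X}-1\big)=l\lambda\iint\rho^l\,(l\lambda\psi+\psi_s)\,Q .
$$
Here $\langle\rho^l\rangle_0\to1$. We fold the integral onto the cell $I_0$, using the periodicity of $Q$. By \eqref{tails} and \eqref{energy}, we may restrict it to $\{|\tau|<3\delta\}$ and replace $\rho^l$ by $1$, at the cost of an error $O(\delta^3)$. Let $E_0$ and $E_1$ be the integrals of $\Psi Q$ and $-\Psi_sQ$ over $\{x\in I_0,\ |\tau|<3\delta\}$. Then
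$$
-\EE X+\tfrac12l\lambda\,\EE X^2=l\lambda E_0-E_1+o(|p-\tilde p|^2),\qquad l=1,2 .
$$
Thus $\EE X=E_1$ and $\EE X^2=2E_0$, up to $o(|p-\tilde p|^2)$. By \eqref{Psi}, up to errors of the same size,
$$
\tfrac12\Lambda_-\EE X^2\leq v_p\cdot(p-\tilde p)\leq\tfrac12\Lambda_+\EE X^2 .
$$

Let $\mathsf H=D^2\gamma(v_p)$ and $\mathsf C=\EE[J_p\otimes J_p]$. Take $\tilde p=\nabla\gamma(v_p+tz)$ with $t\to0$. Then $\tilde p-p=t\mathsf Hz+o(t)$ and $v_p\cdot(p-\tilde p)=\frac12t^2\mathsf Hz\cdot z+o(t^2)$. Hence
$$
\Lambda_-\mathsf{HCH}\leq\mathsf H\leq\Lambda_+\mathsf{HCH}.
$$
The matrix $\mathsf H$ has rank $N-1$. So $\mathsf H^{1/2}\mathsf C\mathsf H^{1/2}$ has exactly $N-1$ nonzero eigenvalues, all in $[1/\Lambda_+,1/\Lambda_-]$. By \eqref{kappa-def}, its trace is $2\kappa$. This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
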